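\documentclass[11pt,letterpaper]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage[text={6.5in, 8.5in}, centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hone}{\mathcal{H}^1}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\title[Vorticity and current in $L^1$]{An $L^1$ estimate on the vorticity and the
current in MHD at any magnetic Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the vorticity and the electric current of every finite-energy weak solution
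of the viscous, resistive MHD system remain bounded in $L^1$ if they are initially finite
measures. \emph{No relation between the viscosity and the resistivity} is assumed, and the
bound is uniform in time and in the strength of an applied constant field. This extends
Constantin's estimate to a system with no maximum principle. For arbitrary finite-energy
data, the gradient of the nonlinear part of the solution is bounded in the Hardy space at
\emph{every} time, and the second and third derivatives of both fields are locally in
space-time $L^{4/3}$ and $L^1$, respectively.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The equations of magnetohydrodynamics (MHD) for an incompressible conducting fluid
in a constant applied field $B$, possibly zero, are
\begin{equation}\label{mhd}
\begin{aligned}
 u_t+u\cdot\nabla u-(B+b)\cdot\nabla b+\nabla p&=\nu\triangle u,\\
 b_t+u\cdot\nabla b-(B+b)\cdot\nabla u&=\eta\triangle b,
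\end{aligned}
\end{equation}
with $\dv u=\dv b=0$. Here $u$ is the velocity, $B+b$ the magnetic field and $p$ the total
pressure. The viscosity $\nu$ and the resistivity $\eta$ are positive, and $\nu/\eta$ is the
\emph{magnetic Prandtl number}. Put $z^\pm=u\pm b$ (the Els\"asser variables),
$a=(\nu+\eta)/2$ and $c=(\nu-\eta)/2$. In three dimensions, the vorticity $\omega=\curl u$ and
the current $j=\curl b$ evolve according to
\begin{equation}\label{curl}
 \bigl(\partial_t+(z^\mp\mp B)\cdot\nabla-a\triangle\bigr)(\omega\pm j)
 =c\,\triangle(\omega\mp j)-\sum_i\nabla z_i^\mp\times\partial_i z^\pm .
\end{equation}

For the Navier-Stokes equations, Constantin \cite{Co90} discovered that the energy controls the
growth of $\|\omega\|_1$, and obtained space-time $L^{4/3-\epsilon}$ bounds on $\nabla^2u$.
Lions \cite{Li96} improved the latter space to $L^{4/3,\infty}$. A blow-up method initiated by
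Vasseur \cite{Va10,ChVa14} led Vasseur and Yang \cite{VaYa21} to $L^{4/3,q}_{loc}$, $q>4/3$, for
suitable solutions; see also \cite{Ya23}.

If $\nu=\eta$, the right-hand side of (\ref{curl}) is integrable in space-time, and
Constantin's computation applies to $|\omega+j|$ and $|\omega-j|$ separately
(cf.\ \cite{HeXi05}). However, $\nu/\eta$ is very small in liquid metals and very large in
tenuous astrophysical plasmas, and for $\nu\ne\eta$ both of the above methods meet an obstruction.
The cross-diffusion in (\ref{curl}) destroys the maximum principle behind the $L^1$ bound, and
returning to the variables $\omega,j$ only trades it for the terms $b\cdot\nabla j$ and
$b\cdot\nabla\omega$. The blow-up method removes the local mean velocity by a change of
frame, and no change of frame removes the local mean magnetic field.

The higher order bounds available for MHD \cite{Wu02,Zh21,WWWY26} are of the
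Foias-Guillop\'e-Temam type \cite{FGT81}, with low exponents in time, such as
$\nabla^2u\in L^{2/3}_tL^2_x$ and $\nabla^3u\in L^{2/5}_tL^2_x$. In addition, linear maximal
regularity places the second derivatives in $L^{5/4}_{loc}$. To our knowledge, it has remained
open whether the estimates of Constantin and Lions hold when $\nu\neq\eta$.

In this article we prove that they do, for all $\nu,\eta>0$, in every dimension, and for every
weak solution in the energy class. The $L^1$ bound on $\omega$ and $j$ is
Theorem~\ref{thm:L1}. It follows from a stronger statement, Theorem~\ref{thm:w}, which asks
nothing of the data beyond finite energy: once the linear evolution is subtracted, the gradient
of the solution is bounded in the \emph{Hardy space} $\Hone$ at every time, and on each dyadic
time interval the second and third derivatives are bounded in $L^{4/3}$ and $L^1$. All the bounds
are linear in the energy and independent of $B$. In particular, $u(t)$ and $b(t)$ lie in
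$W^{1,1}_{loc}$ for every $t>0$. Thus a current sheet or a vortex sheet cannot be present
\emph{even at a singular time}.

The proof has two components. The first is a substitute for the maximum principle. On functions
whose spectrum lies in a \emph{narrow ball}, the Laplacian is close in $L^1$ to multiplication
by a negative number. The cross-diffusion then becomes a coupling of order zero, which the damping
dominates because $|c|<a$. This handles one frequency at a time. Smoothing estimates of this kind
are known for a scalar carried by a single Lipschitz flow, where one can use Lagrangian
coordinates \cite{Hm05,BCD11}; here there are two drifts, and both are rough.

The second component is the summation over frequencies. We cut off each Els\"asser field by a
\emph{maximal function of its own gradient}, and control the motion of the cut-off by the Div-Curl
Lemma \cite{CLMS93}. The Div-Curl Lemma was combined with a maximal function weight in a
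Constantin-type computation by Bradshaw and Gruji\'c \cite{BrGr15}, who proved a conditional
$L\log L$ bound on the Navier-Stokes vorticity. The Hardy space bound on the pressure Hessian that
we use comes from \cite{CLMS93}, and also plays a central part in \cite{Va10}.

\section{Tools from harmonic analysis}

We work in $\R^d$, $d\ge2$, with functions that may be complex or tensor valued.

\medskip

\texttt{Littlewood-Paley projections} \ (\cite{BCD11})

For a Schwartz function $\psi$ and $\lambda>0$, let $\psi_\lambda=\lambda^d\psi(\lambda\,\cdot)$.
Fix a radial Schwartz function $\varphi$ with $0\le\hat\varphi\le1$, $\hat\varphi=1$ for
$|\xi|\le1$ and $\hat\varphi=0$ for $|\xi|\ge2$, and set
\[
 S_\lambda F=\varphi_\lambda*F,\qquad P_\lambda=S_\lambda-S_{\lambda/2}.
\]
Sums over $\lambda$ always run over integer powers of two. We call a Schwartz function $\psi$
\emph{annular} if $\hat\psi$ is supported in $\{1/2\le|\xi|\le2\}$. In that case
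$\psi_\lambda*F=\psi_\lambda*(P_{\lambda/2}+P_\lambda+P_{2\lambda})F$. Bernstein's inequality
states that $\|\nabla F\|_p\le C\delta\|F\|_p$, $1\le p\le\infty$, if $\hat F$ is supported in
$\{|\xi|\le\delta\}$.

\medskip

\texttt{Maximal functions and the Hardy space} \ (\cite{FeSt72,St93})

The Hardy-Littlewood maximal operator $M$ is bounded on $L^p$ for $p>1$, and
$|\psi_\lambda*F|\le C_\psi MF$ for every Schwartz function $\psi$. The Hardy space is defined by
the norm $\|F\|_{\Hone}=\|\sup_{\lambda>0}|S_\lambda F|\,\|_1$. This norm is equivalent to the sum
of the $L^1$ norms of $F$ and of its Riesz transforms, and the Riesz transforms are bounded on
$\Hone$. Moreover,
\begin{equation}\label{hardy}
 \Bigl\|\sup_{\lambda>0}|\psi_\lambda*F|\Bigr\|_1\le C_\psi\|F\|_{\Hone},\qquad
 \|P_\lambda F\|_{\Hone}\le C\|P_\lambda F\|_1 .
\end{equation}

\medskip

\texttt{Div-Curl Lemma} \ (Coifman, Lions, Meyer, Semmes \cite{CLMS93})

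If $v\in L^2$ is divergence free and $\nabla g\in L^2$, then
$\|v\cdot\nabla g\|_{\Hone}\le C\|v\|_2\|\nabla g\|_2$.

\medskip

\texttt{Gagliardo-Nirenberg inequality} \ (\cite{Ni59})

We have $\|\nabla F\|_{4/3}^2\le C\|F\|_2\|\nabla^2F\|_1$. By H\"older's inequality, on any time
interval,
\begin{equation}\label{GN}
 \iint|\nabla F|^{4/3}\,dx\,dt\le C\Bigl(\int\|F\|_2^2\,dt\Bigr)^{1/3}
 \Bigl(\int\|\nabla^2F\|_1\,dt\Bigr)^{2/3}.
\end{equation}

\medskip

\texttt{A maximal commutator estimate}

The next lemma is a maximal form of the DiPerna-Lions commutator lemma \cite{DiLi89}. It is
proved by the argument used for the Div-Curl Lemma in \cite{CLMS93}.

\begin{lemma}\label{lem:comm}
Let $v\in H^1$ be divergence free, $F\in L^2$, and $\psi$ a Schwartz function. Put
$\Gamma_\lambda=v\cdot\nabla(\psi_\lambda*F)-\psi_\lambda*\dv(vF)$. Then
\[
 \Bigl\|\sup_{\lambda>0}|\Gamma_\lambda|\Bigr\|_1\le C_\psi\|\nabla v\|_2\|F\|_2 .
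\]
If $\psi=\varphi$, then $\Gamma_\lambda\to0$ in $L^1$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
We have $\Gamma_\lambda(x)=\int\nabla(\psi_\lambda)(x-x')\cdot(v(x)-v(x'))F(x')\,dx'$. Let
$q=2d/(d+1)$ and $M_qF=(M|F|^q)^{1/q}$. The dual exponent $q'=2d/(d-1)$ is also the Sobolev
exponent of $q$. At a Lebesgue point $x$ of $v$, the Sobolev-Poincar\'e inequality and a
telescoping sum of averages give
\[
 \Bigl(r^{-d}\int_{|x'-x|<r}|v(x)-v(x')|^{q'}dx'\Bigr)^{1/q'}\le Cr\,M_q(\nabla v)(x),
\]
and therefore
\[
 \int_{|x'-x|<r}|v(x)-v(x')|\,|F(x')|\,dx'\le Cr^{d+1}M_q(\nabla v)(x)\,M_qF(x).
\]
Use this with $r=2^m/\lambda$, $m\ge0$, together with
$|\nabla(\psi_\lambda)(x)|\le C_\psi\lambda^{d+1}(1+\lambda|x|)^{-d-2}$. It follows that
$|\Gamma_\lambda|\le C_\psi M_q(\nabla v)\,M_qF$, and $M_q$ is bounded on $L^2$ since $q<2$. For
$\psi=\varphi$ and $F\in C_c^\infty$, both terms of $\Gamma_\lambda$ tend to $v\cdot\nabla F$ in
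$L^1$. The last assertion follows by density.
\end{proof}

\medskip

\texttt{The Laplacian on a narrow ball of frequencies}

\begin{lemma}\label{lem:narrow}
For every $\epsilon>0$ there are annular functions $\theta^1,\dots,\theta^n$ and numbers
$\kappa_1,\dots,\kappa_n$ in $[1/4,4]$ such that, for all $\lambda>0$ and $1\le p\le\infty$,
\[
 P_\lambda F=\sum_{k=1}^n\theta^k_\lambda*F,\qquad
 \|\theta^k_\lambda*F\|_p\le C_\epsilon\|P_\lambda F\|_p,
\]
and
\[
 \|(\triangle+\kappa_k\lambda^2)f\|_1\le\epsilon\lambda^2\|f\|_1
 \quad\text{whenever } f=\theta^k_\lambda*F\in L^1 .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. Cover $\{1/2\le|\xi|\le2\}$ by finitely many balls of radius
$\delta<1$ with centers $\xi_k$ in this set. Let $\zeta_k\in C_c^\infty$ be a subordinate partition
of unity, let $\hat\theta^k$ be $\zeta_k$ times the symbol of $P_1$, and put
$\kappa_k=|\xi_k|^2$. The first two claims are then clear. For the third, write
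$f=e^{i\xi_k\cdot x}g$, where $\hat g$ is supported in $\{|\xi|\le\delta\}$. By Bernstein's
inequality,
\[
 \|(\triangle+\kappa_k)f\|_1=\|\triangle g+2i\xi_k\cdot\nabla g\|_1\le C\delta\|f\|_1,
\]
with $C$ depending only on $d$. Take $\delta\le\epsilon/C$.
\end{proof}

\section{Setting and the results}

Let $d\ge2$, $B\in\R^d$ and $0<T\le\infty$. If $d\neq3$, the curl means the matrix
$(\partial_iu_k-\partial_ku_i)$. For a pair $F=(F^+,F^-)$ we write $|F|=|F^+|+|F^-|$ and
\[
 (LF)^\pm=\triangle(aF^\pm+cF^\mp).
\]
With $\PP$ denoting the Leray projector, (\ref{mhd}) is equivalent to the following system for
$z=(z^+,z^-)$:
\begin{equation}\label{els}
 \partial_tz^\pm\mp B\cdot\nabla z^\pm=(Lz)^\pm-\cN^\pm,\qquad
 \cN^\pm=\PP(z^\mp\cdot\nabla z^\pm)=\PP\,\partial_i(z_i^\mp z^\pm).
\end{equation}
Repeated coordinate indices are summed. By a \emph{weak solution} we mean a divergence free
distributional solution of (\ref{els}), weakly continuous from $[0,T)$ to $L^2$, for which
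\[
 E=\sup_{0\le t<T}\bigl(\|u\|_2^2+\|b\|_2^2\bigr)
 +\int_0^T\bigl(\nu\|\nabla u\|_2^2+\eta\|\nabla b\|_2^2\bigr)\,dt<\infty .
\]
No energy inequality, global or local, is required. The classical Leray-type construction
\cite{DuLi72,SeTe83}, which is unaffected by the skew-symmetric terms containing $B$, provides
such a solution for all divergence free $L^2$ data, with $T=\infty$ and
$E\le2(\|u_0\|_2^2+\|b_0\|_2^2)$.

Let $U(t)$ be the semigroup of the linear system obtained by deleting $\cN$ from (\ref{els}). In
the three theorems below, \emph{$C$ depends only on $d$ and $\nu/\eta$}. We write
$\|\cdot\|_{TV}$ for the total variation of a measure.

\begin{theorem}\label{thm:L1}
Let $\nu,\eta>0$, and let $(u,b)$ be a weak solution for which $\omega_0$ and $j_0$ are finite
measures. Then $\omega,j\in C((0,T);L^1)$ and
\[
 \sup_{0<t<T}\bigl(\|\omega(t)\|_1+\|j(t)\|_1\bigr)
 \le C\Bigl(\|\omega_0\|_{TV}+\|j_0\|_{TV}+\frac Ea\Bigr).
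\]
\end{theorem}

\begin{theorem}\label{thm:w}
Let $z$ be any weak solution, and $w(t)=z(t)-U(t)z_0$. Then $\nabla w\in C((0,T);L^1)$, and for
every $t\in(0,T)$,
\[
 \|\nabla w(t)\|_{\Hone}+a^{2/3}\int_{t/2}^t\!\int|\nabla^2w|^{4/3}\,dx\,ds
 +a\int_{t/2}^t\|\nabla^3w\|_{\Hone}\,ds\le C\,\frac Ea .
\]
\end{theorem}

For data in the Besov space $\dot B^1_{1,1}$ nothing has to be subtracted, and the integrals
converge on the whole time interval.

\begin{theorem}\label{thm:global}
Let $z$ be a weak solution with $I_0=\sum_\lambda\|\nabla P_\lambda z_0\|_1<\infty$. Then
\[
 \sup_{0\le t<T}\|\nabla z(t)\|_{\Hone}+a^{2/3}\int_0^T\!\!\int|\nabla^2z|^{4/3}\,dx\,dt
 +a\int_0^T\|\nabla^3z\|_{\Hone}\,dt\le C\Bigl(I_0+\frac Ea\Bigr).
\]
\end{theorem}

\begin{remark}
Since $U(t)z_0$ is smooth for $t>0$, Theorem~\ref{thm:w} shows that every weak solution satisfies
$\nabla^2u,\nabla^2b\in L^{4/3}_{loc}$ and $\nabla^3u,\nabla^3b\in L^1_{loc}$ in
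$(0,T)\times\R^d$. If $B=0$, then $U(t)$ acts on $u$ and $b$ by two heat flows, and
Theorem~\ref{thm:w} gives the separate bounds
\[
 \|\omega(t)\|_1\le\|\omega_0\|_{TV}+CE/a,\qquad \|j(t)\|_1\le\|j_0\|_{TV}+CE/a .
\]
The dependence of $C$ on $\nu/\eta$ is discussed in Remark~\ref{rem:Pm}.
\end{remark}

We turn to the proofs. Replacing $z$ by $a^{-1}z(t/a,x)$ and $B$ by $B/a$, we may assume that
\[
 a=1,\qquad |c|<1 .
\]
Put $\gamma=(1-|c|)/8$, and fix the functions $\theta^k$ of Lemma~\ref{lem:narrow} with
$\epsilon=\gamma/2$. From now on, $C$ and the constants implied by $\lesssim$ depend only on $d$
and $c$. Under the scaling
\begin{equation}\label{scaling}
 z\mapsto\mu z(\mu^2t,\mu x),\qquad B\mapsto\mu B,
\end{equation}
every term in the three theorems is multiplied by $\mu^{2-d}$ (in the case of $I_0$, for dyadic
$\mu$).

\medskip

\texttt{The linear part and the remainder}

Let $y_0=(y_0^+,y_0^-)\in L^2$ be any divergence free pair, and put $y=U(t)y_0$ and $w=z-y$. The
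choice of $y_0$ will be made later. The symbol of $U(t)$ is smooth, and its Euclidean operator
norm is at most $e^{-(1-|c|)|\xi|^2t}$, because the terms containing $B$ are skew-symmetric. Hence,
for $m=0,1,2$,
\begin{equation}\label{lin}
\begin{gathered}
 \|\nabla^my(t)\|_2\lesssim t^{-m/2}\|y_0\|_2,\qquad
 \int_0^\infty\|\nabla^{m+1}y\|_2^2\,dt\lesssim\|\nabla^my_0\|_2^2,\\
 \lambda^2\int_0^\infty\|P_\lambda y\|_2\,dt\lesssim\|P_\lambda y_0\|_2 .
\end{gathered}
\end{equation}
We also have Duhamel's formula and, since $\|z_i^\mp z^\pm\|_1\lesssim E$, a bound on its
integrand:
\begin{equation}\label{duhamel}
 w(t)=U(t)w_0-\int_0^tU(t-s)\cN(s)\,ds,\qquad \|\nabla P_\lambda\cN(s)\|_1\lesssim\lambda^2E .
\end{equation}

\medskip

\texttt{Two material derivatives}

Set
\[
 D^\pm=\partial_t+(z^\mp\mp B)\cdot\nabla .
\]
Call a function \emph{admissible} if, for each $T'<T$, it is Lipschitz on $[0,T']\times\R^d$ and
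belongs to $L^\infty(0,T';L^1)$ together with its first derivatives in $t$ and $x$. An admissible
$g$ lies in $W^{1,1}\cap H^1$ at almost every time, so the transport term in $D^\pm g$ has integral
zero. Thus
\begin{equation}\label{transport}
 \int g(t)\,dx-\int g(s)\,dx=\int_s^t\!\!\int D^\pm g\,dx\,dt'
 \qquad\text{for all } 0\le s\le t<T .
\end{equation}
We will use the chain rule for Lipschitz functions, which holds almost everywhere. In particular,
$|D^\pm\max_i|g_i|\,|\le\max_i|D^\pm g_i|$ for a finite family.

Suppose that $\hat\psi\in C_c^\infty$. Summing the bound in (\ref{duhamel}) over the frequencies
that meet the support of $\hat\psi$, we see that $\psi*\nabla\cN\in L^\infty_tL^1_x$. Having
compact spectrum, this function and all its $x$-derivatives belong to
$L^\infty_t(L^1\cap L^\infty)$. Also, $U(t)$ is bounded on $L^1$ functions with spectrum in a
fixed ball, locally uniformly in $t$. Therefore (\ref{els}) and (\ref{duhamel}) show that
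$\psi*\nabla z$ is bounded and Lipschitz, and that $\psi*\nabla w$ is admissible whenever
$\psi*\nabla w_0\in L^1$. These facts are used only qualitatively.

Applying $\psi_\lambda*\nabla$ to (\ref{els}), and then subtracting the equation for $y$, we get
\begin{align}
 D^\pm(\psi_\lambda*\nabla z^\pm)&=\psi_\lambda*\nabla(Lz)^\pm+R^\pm[\psi_\lambda],
 \label{eqz}\\
 D^\pm(\psi_\lambda*\nabla w^\pm)&=\psi_\lambda*\nabla(Lw)^\pm+R^\pm[\psi_\lambda]
 -z^\mp\cdot\nabla(\psi_\lambda*\nabla y^\pm),\label{eqw}
\end{align}
where
\[
 R^\pm[\psi_\lambda]=z^\mp\cdot\nabla(\psi_\lambda*\nabla z^\pm)-\psi_\lambda*\nabla\cN^\pm .
\]

\medskip

\texttt{The nonlinear term}

We need two estimates on $R$. The first controls its supremum over $\lambda$. The second, which
rests on Bony's decomposition \cite{Bo81}, isolates the part of $R$ that is not directly summable
in $\lambda$. Write $\ell_\lambda=S_{\lambda/16}z$.

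\begin{lemma}\label{lem:R}
The following hold at every time at which $z\in H^1$.

\emph{(a)} If $\hat\psi\in C_c^\infty$, then
$\|\sup_{\lambda>0}|R[\psi_\lambda]|\,\|_1\le C_\psi\|\nabla z\|_2^2$. Moreover,
$R[\varphi_\lambda]$ converges in $L^1$ as $\lambda\to\infty$.

\emph{(b)} There is a finite set $\Psi$ of annular functions, depending only on $d$ and $c$, with
the following property. If
\[
 Y^\pm_\lambda=\max_{\psi\in\Psi}|\psi_\lambda*\nabla z^\pm|,\qquad
 Q_\lambda=|\nabla\ell^+_\lambda|\,Y_\lambda^-+|\nabla\ell^-_\lambda|\,Y_\lambda^+,
\]
then $|R[\theta^k_\lambda]|\lesssim Q_\lambda+\rho_\lambda$ for all $k$, where
$\sum_\lambda\|\rho_\lambda\|_1\lesssim\|\nabla z\|_2^2$.
\end{lemma}

\begin{proof}
We treat $R^+$; the other sign is symmetric.

(a) We have $\partial_m\cN^+_l=\dv(z^-\partial_mz^+_l)+\Pi_{ml}$, where
\[
 \Pi_{ml}=\partial_mz^-\cdot\nabla z_l^+
 +\partial_m\partial_l(-\triangle)^{-1}\bigl(\partial_iz^-\cdot\nabla z_i^+\bigr).
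\]
Each $\partial_mz^-$ is divergence free. By the Div-Curl Lemma and the boundedness of the Riesz
transforms, $\|\Pi\|_{\Hone}\lesssim\|\nabla z\|_2^2$. The entries of $R^+[\psi_\lambda]$ are
$\Gamma_\lambda-\psi_\lambda*\Pi_{ml}$, where $\Gamma_\lambda$ is the commutator of
Lemma~\ref{lem:comm} with $v=z^-$ and $F=\partial_mz_l^+$. Both claims follow from that lemma and
(\ref{hardy}).

(b) Let $K$ be the kernel of the operator $\theta^k*\nabla\PP$. Its entries are annular. As
$\PP z^+=z^+$, we have $R^+[\theta^k_\lambda]=\cC(z^-,z^+)$, where, for divergence free $v$,
\begin{align*}
 \cC(v,g)(x)&=\lambda\bigl(v\cdot\nabla(K_\lambda*g)-K_\lambda*(v\cdot\nabla g)\bigr)(x)\\
 &=\lambda\int\partial_i(K_\lambda)(x')\,\bigl(v_i(x)-v_i(x-x')\bigr)\,g(x-x')\,dx'.
\end{align*}
Split $z=\ell+h$ with $\ell=\ell_\lambda$. The spectra of $\ell$ and of
$\ell^-\cdot\nabla\ell^+$ lie in $\{|\xi|\le\lambda/4\}$, so $\cC(\ell^-,\ell^+)=0$. The integral
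formula gives $\|\cC(h^-,h^+)\|_1\lesssim\lambda^2\|h\|_2^2$. In
\[
 \cC(h^-,\ell^+)(x)=-\lambda\int K_\lambda(x')\,h_i^-(x-x')\,\partial_i\ell^+(x-x')\,dx'
\]
replace $\partial_i\ell^+(x-x')$ by $\partial_i\ell^+(x)$. In the integral formula for
$\cC(\ell^-,h^+)$ replace $\ell^-_i(x)-\ell^-_i(x-x')$ by $x'_m\partial_m\ell_i^-(x)$. The two
Taylor remainders have $L^2_x$ norms at most $C|x'|\,\|\nabla^2\ell\|_2$ and
$C|x'|^2\|\nabla^2\ell\|_2$, respectively. Hence each replacement produces an error of $L^1$ norm at
most $C\|h\|_2\|\nabla^2\ell\|_2$. Let $\rho_\lambda$ be the sum of the moduli of these errors and of
$\cC(h^\mp,h^\pm)$, over all $k$ and both signs. By Plancherel's theorem,
\[
 \sum_\lambda\|\rho_\lambda\|_1\lesssim
 \sum_\lambda\bigl(\lambda^2\|z-\ell_\lambda\|_2^2+\lambda^{-2}\|\nabla^2\ell_\lambda\|_2^2\bigr)
 \lesssim\|\nabla z\|_2^2 .
\]
What remains is a finite sum of products of an entry of $\nabla\ell^\pm$ with an entry of
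$\lambda\,\zeta_\lambda*h^\mp$, where $\zeta$ is an entry of $K$ or of $x_m\partial_iK$. Each such
$\zeta$ is annular, and so are the functions $\psi^i=\partial_i\triangle^{-1}\zeta$. Since
\[
 \lambda\,\zeta_\lambda*h^\mp=\lambda\,\zeta_\lambda*z^\mp=\psi^i_\lambda*\partial_iz^\mp,
\]
we can take $\Psi$ to be the set of all these $\psi^i$.
\end{proof}

\medskip

\texttt{Damping at a single frequency}

Fix $\lambda$ and $k$, suppose that $\nabla P_\lambda w_0\in L^1$, and let
$f^\pm=\theta^k_\lambda*\nabla w^\pm$. These functions are admissible. Equation (\ref{eqw}) reads
\[
 D^\pm f^\pm=-\kappa_k\lambda^2(f^\pm+cf^\mp)+e^\pm+r^\pm,
\]
where
\[
 e^\pm=(\triangle+\kappa_k\lambda^2)(f^\pm+cf^\mp),\qquad
 r^\pm=R^\pm[\theta^k_\lambda]-z^\mp\cdot\nabla(\theta^k_\lambda*\nabla y^\pm).
\]
Consequently, almost everywhere,
\begin{equation}\label{pointwise}
 D^\pm|f^\pm|\le H^\pm+|r^\pm|,\qquad
 H^\pm=-\kappa_k\lambda^2|f^\pm|+\kappa_k\lambda^2|c|\,|f^\mp|+|e^\pm| .
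\end{equation}
Lemma~\ref{lem:narrow} gives $\|e\|_1\le\gamma\lambda^2\|f\|_1$, while
$\kappa_k(1-|c|)\ge2\gamma$. Adding the two signs, we arrive at the inequality that replaces the
maximum principle:
\begin{equation}\label{damping}
 \int(H^++H^-)\,dx\le-\gamma\lambda^2\|f\|_1 .
\end{equation}
By (\ref{transport}), it follows that $\frac{d}{dt}\|f\|_1+\gamma\lambda^2\|f\|_1\le\|r\|_1$. The
first term of $r$ is estimated by Lemma~\ref{lem:R}(a). For the second, (\ref{lin}) gives
\begin{equation}\label{ysource}
 \int_0^T\|z^\mp\cdot\nabla(\theta^k_\lambda*\nabla y^\pm)\|_1\,dt
 \lesssim E^{1/2}\|P_\lambda y_0\|_2 .
\end{equation}
Integrating in time and summing over $k$, we obtain
\begin{equation}\label{single}
 X_\lambda:=\lambda^2\int_0^T\|\nabla P_\lambda w\|_1\,dt
 \lesssim\|\nabla P_\lambda w_0\|_1+E+\|y_0\|_2^2 .
\end{equation}
The same computation applies to $f=\theta^k_\lambda*U(t)F$, with $r=0$ and with
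$\partial_t\mp B\cdot\nabla$ in place of $D^\pm$. It shows that, uniformly in $B$,
\begin{equation}\label{semigroup}
 \|U(t)P_\lambda F\|_1\lesssim e^{-\gamma\lambda^2t}\|P_\lambda F\|_1 .
\end{equation}

\medskip

\texttt{Summation over frequencies}

In (\ref{single}) the whole energy is spent on each frequency. The main step of the proof is to
show that it need only be spent once.

\begin{proposition}\label{prop:sum}
Suppose that
\[
 \cE=E+\|y_0\|_{H^2}^2+\sum_{\lambda\ge1}\|\nabla P_\lambda w_0\|_1<\infty .
\]
Then $\sum_{\lambda\ge1}X_\lambda\lesssim\cE$.
\end{proposition}

\begin{proof}
By (\ref{single}), $X_\lambda\lesssim\cE$ for each $\lambda\ge1$. Fix a dyadic $N\ge2$ and put
$X=\sum_{2\le\lambda\le N}X_\lambda$. Then $X$ is finite, and
\begin{equation}\label{ends}
 \sum_{1\le\lambda\le2N}X_\lambda\lesssim X+\cE .
\end{equation}
It suffices to prove $X\lesssim\cE$ uniformly in $N$. Unless stated otherwise, $\lambda$ is dyadic
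with $2\le\lambda\le N$, and $\iint$ is the integral over $(0,T)\times\R^d$.

Introduce the maximal functions
\[
 A^\pm=\max_{\lambda}\,\max\bigl\{|\nabla\ell_\lambda^\pm|,\,Y^\pm_\lambda\bigr\},\qquad
 G=C_0\,M(|\nabla z|+|\nabla y|).
\]
Here $C_0\lesssim1$ is chosen so that $A^\pm\le G$ and $|\theta^k_\lambda*\nabla w^\pm|\le G$ for all
$\lambda$ and $k$. The functions $A^\pm$ are Lipschitz. By the maximal theorem and (\ref{lin}),
\begin{equation}\label{G}
 \iint G^2\lesssim\cE .
\end{equation}

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$, with $|\chi'|\le2$. Let $\Lambda\ge1$ be a number to be chosen; no implied constant
below depends on it. For each $\lambda$ and $k$, with $f^\pm$ as above, set
\[
 g^\pm=\min\{|f^\pm|,\lambda^2\}\;\chi\Bigl(\frac{A^\pm}{\Lambda\lambda^2}\Bigr),\qquad
 \sigma^\pm=\mathbf 1_{\{|f^\pm|<\lambda^2\}}\;\chi\Bigl(\frac{A^\pm}{\Lambda\lambda^2}\Bigr).
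\]
The function $g^\pm$ is admissible. Note that it involves only one of the two Els\"asser fields,
so that it can be differentiated along $D^\pm$. By the chain rule, (\ref{pointwise}), and the
inequality $-H^\pm\le4\lambda^2|f^\pm|$,
\[
 D^\pm g^\pm\le H^\pm+4\lambda^2(1-\sigma^\pm)|f^\pm|+\sigma^\pm|r^\pm|
 +\frac2\Lambda\,|D^\pm A^\pm|\,\mathbf 1_{\{\Lambda\lambda^2\le A^\pm\le2\Lambda\lambda^2\}} .
\]
Integrate over $(0,T')\times\R^d$, sum over $\lambda$, $k$ and the signs, and let $T'\uparrow T$.
Using (\ref{transport}), (\ref{damping}) and $0\le g^\pm\le|f^\pm|$, we find
\begin{equation}\label{master}
 X\lesssim\cE+J_1+J_2+J_3,
\end{equation}
where $J_1$, $J_2$, $J_3$ are the contributions of the last three terms. We estimate them in turn.

\texttt{lost damping}

If $\sigma^\pm<1$, then $|f^\pm|\ge\lambda^2$ or $A^\pm>\Lambda\lambda^2$. In both cases
$\lambda^2\le G$. Hence
\[
 J_1\lesssim\iint G\sum_{\lambda^2\le G}\lambda^2\lesssim\iint G^2\lesssim\cE .
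\]

\texttt{stretching}

Since $\sum_{\lambda\ge1}\|P_\lambda y_0\|_2\lesssim\|y_0\|_{H^2}$, Lemma~\ref{lem:R}(b) and
(\ref{ysource}) give
\[
 J_2\lesssim\cE+\sum_{\lambda,k,\pm}\iint\sigma^\pm Q_\lambda .
\]
Both products in $Q_\lambda$ contain one factor of each sign, so $Q_\lambda\le2A^+A^-$. Where
$\sigma^\pm\neq0$ we have $A^\pm\le2\Lambda\lambda^2$. Therefore
$\sigma^\pm Q_\lambda\le4\Lambda\lambda^2G$, and
\[
 \sum_{\lambda,k,\pm}\iint_{\{\lambda^2<\Lambda G\}}\sigma^\pm Q_\lambda
 \lesssim\Lambda\iint G\sum_{\lambda^2<\Lambda G}\lambda^2\lesssim\Lambda^2\cE .
\]
On the complementary set $\{G\le\lambda^2/\Lambda\}$, we use $z=w+y$ to write
\[
 Q_\lambda\le G\,(Y^+_\lambda+Y_\lambda^-)\le\sum_{\psi\in\Psi}
 \Bigl(\frac{\lambda^2}{\Lambda}|\psi_\lambda*\nabla w|+G\,|\psi_\lambda*\nabla y|\Bigr).
\]
The integral of the first term is at most
$C\Lambda^{-1}(X_{\lambda/2}+X_\lambda+X_{2\lambda})$. That of the second is at most
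$C\lambda^{-1}\cE$, by (\ref{G}), (\ref{lin}) and
$\|\psi_\lambda*\nabla y\|_2\lesssim\lambda^{-1}\|\nabla^2y\|_2$. Summing with the help of
(\ref{ends}),
\[
 J_2\lesssim\Lambda^2\cE+\Lambda^{-1}X .
\]

\texttt{motion of the cut-off}

At a given point, at most one dyadic $\lambda$ satisfies
$\Lambda\lambda^2\le A^\pm\le2\Lambda\lambda^2$. Thus
\[
 J_3\lesssim\Lambda^{-1}\sum_\pm\iint_{\{A^\pm\ge1\}}|D^\pm A^\pm| .
\]
Now $A^\pm$ is the maximum of finitely many functions $|\psi_\mu*\nabla z^\pm|$, with
$\psi\in\Psi\cup\{\varphi\}$ and $\mu\le N$. Each of these kernels has spectrum in
$\{|\xi|\le2N\}$. In the diffusion term of (\ref{eqz}) we may therefore replace $z$ by
$y+S_1w+\sum_{2\le\lambda\le2N}P_\lambda w$. This gives $|D^\pm A^\pm|\lesssim\Omega_1+\Omega_2$,
where
\begin{gather*}
 \Omega_1=\sum_{\psi\in\Psi\cup\{\varphi\}}\Bigl(\sup_{\mu>0}|R[\psi_\mu]|
 +\sum_{2\le\lambda\le2N}\sup_{\mu>0}|\psi_\mu*\nabla LP_\lambda w|\Bigr),\\
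 \Omega_2=M\bigl(|\nabla^3y|+|\nabla^3S_1w|\bigr).
\end{gather*}
By Lemma~\ref{lem:R}(a), (\ref{hardy}), Bernstein's inequality and (\ref{ends}), we have
$\iint\Omega_1\lesssim\cE+X$. By (\ref{lin}) and $\|\nabla^3S_1w\|_2\lesssim\|\nabla w\|_2$, we have
$\iint\Omega_2^2\lesssim\cE$. On the set $\{A^\pm\ge1\}$ we have $G\ge1$, so the integral of
$\Omega_2$ over this set is at most $\iint G\,\Omega_2\lesssim\cE$. Altogether,
\[
 J_3\lesssim\Lambda^{-1}(\cE+X).
\]

Inserting the three estimates into (\ref{master}) yields
$X\le C_1\Lambda^2\cE+C_1\Lambda^{-1}X$, where $C_1\ge1$ depends only on $d$ and $c$. Since $X$ is
finite, the choice $\Lambda=2C_1$ gives $X\lesssim\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:w}]
By (\ref{scaling}) we may assume that $t=1<T$. Take $y_0=z_0$, so that $w_0=0$. From
(\ref{duhamel}) and (\ref{semigroup}),
\begin{equation}\label{low}
 \|\nabla P_\lambda w(s)\|_1\lesssim\lambda^2E,\qquad 0\le s\le1 .
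\end{equation}
On the other hand, (\ref{single}) gives
$\int_0^1\|\nabla P_\lambda w\|_1\,ds\lesssim\lambda^{-2}E$. Using the former bound for
$\lambda<1$ and the latter for $\lambda\ge1$, we find a time $\tau\in(1/4,1/2)$ at which
$\sum_\lambda\|\nabla P_\lambda w(\tau)\|_1\lesssim E$. By (\ref{lin}), also
$\|y(\tau)\|^2_{H^2}\lesssim E$.

Apply Proposition~\ref{prop:sum} with $\tau$ as the initial time, and use (\ref{low}) again for
$\lambda<1$. The result is
\[
 \sum_\lambda\lambda^2\int_\tau^1\|\nabla P_\lambda w\|_1\,ds\lesssim E .
\]
Since $w=\sum_\lambda P_\lambda w$ in $L^2$, it follows from (\ref{hardy}) that
\begin{equation}\label{third}
 \|\nabla w(\tau)\|_{\Hone}+\int_\tau^1\|\nabla^3w\|_{\Hone}\,ds\lesssim E .
\end{equation}
This is the required bound on $\nabla^3w$. The bound on $\nabla^2w$ follows from (\ref{GN}) with
$F=\nabla w$.

Next, let $\mathcal F$ be a finite set of positive rationals, and
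$g^\pm=\max_{\mu\in\mathcal F}|S_\mu\nabla w^\pm|$. These functions are admissible, and (\ref{eqw})
gives
\[
 |D^\pm g^\pm|\le\sup_{\mu>0}|S_\mu\nabla Lw|+\sup_{\mu>0}|R[\varphi_\mu]|+C|z|\,M(\nabla^2y).
\]
By (\ref{third}), Lemma~\ref{lem:R}(a) and (\ref{lin}), the integral of the right-hand side over
$(\tau,1)\times\R^d$ is at most $CE$. So (\ref{transport}) and (\ref{third}) imply
$\|g^\pm(1)\|_1\lesssim E$. Letting $\mathcal F$ exhaust the positive rationals, we conclude by
monotone convergence that $\|\nabla w(1)\|_{\Hone}\lesssim E$.

It remains to prove continuity. Consider (\ref{eqw}) with the kernel $\varphi_\mu$. As
$\mu\to\infty$, each of the three terms on the right converges in $L^1(\R^d)$ at almost every time
in $(\tau,1)$. By the bound just used and dominated convergence, each converges in
$L^1((\tau,1)\times\R^d)$. Also, $S_\mu\nabla w(\tau)$ converges in $L^1$. Applying
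(\ref{transport}) to $|(S_\mu-S_{\mu'})\nabla w^\pm|$, we see that $S_\mu\nabla w$ is Cauchy in
$C([\tau,1];L^1)$. Its limit is $\nabla w$. In the original variables, $\nabla w$ is thus
continuous on $[t/2,t]$ for every $t<T$, and hence on $(0,T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Take $y=0$, so that $w=z$. Proposition~\ref{prop:sum}, rescaled by (\ref{scaling}), gives
$\sum_{\lambda\ge\lambda_0}X_\lambda\lesssim I_0+E$ for every dyadic $\lambda_0$. Let
$\lambda_0\to0$ and use (\ref{hardy}) to get
\[
 \|\nabla z_0\|_{\Hone}+\int_0^T\|\nabla^3z\|_{\Hone}\,dt\lesssim I_0+E .
\]
The other two bounds follow from this exactly as they followed from (\ref{third}), with $(0,t)$ in
place of $(\tau,1)$. The functions $S_\mu\nabla z$ are admissible because $\nabla z_0\in L^1$, and
the term containing $y$ is now absent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L1}]
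With $w$ as in Theorem~\ref{thm:w}, we have $\curl z(t)=\curl w(t)+U(t)\curl z_0$. The kernel of
$U(t)$ is a Schwartz function depending continuously on $t>0$. In view of Theorem~\ref{thm:w}, it is
therefore enough to show that
\[
 \|U(t)F\|_1\lesssim\|F\|_{TV}
\]
for every pair of finite measures $F$, uniformly in $t$ and $B$. By scaling, let $t=1$. For the high
frequencies, (\ref{semigroup}) gives
$\sum_{\lambda\ge2}\|U(1)P_\lambda F\|_1\lesssim\|F\|_{TV}$. For the low frequencies we compare
$U$ with the translations $(V(s)F)^\pm=F^\pm(\cdot\pm sB)$, which are isometries of $L^1$:
\[
 U(1)S_1F=V(1)S_1F+\int_0^1V(1-s)\,L\,U(s)S_1F\,ds .
\]
By Bernstein's inequality and (\ref{semigroup}),
\[
 \|LU(s)S_1F\|_1\lesssim\sum_{\lambda\le1}\lambda^2\|U(s)P_\lambda F\|_1\lesssim\|F\|_{TV},
\]
and the theorem follows.
\end{proof}

\begin{remark}\label{rem:Pm}
Already for $d=2$, the best constant in Theorem~\ref{thm:L1} tends to infinity as $\nu/\eta\to0$
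or $\nu/\eta\to\infty$. To see this, fix $\eta=1$ and $B\neq0$, and suppose that one constant $C$
works along a sequence $\nu\to0$. Let $\omega_0$ be a Schwartz function of mean zero, and
$u_0\in L^2$ the corresponding velocity. Apply Theorem~\ref{thm:L1} to a Leray solution with data
$(\delta u_0,0)$, divide by $\delta$, and let $\delta\to0$. As $E=O(\delta^2)$,
Theorem~\ref{thm:w} leaves the linear inequality
\begin{equation}\label{mult}
 \|m(D)\omega_0\|_1\le C\|\omega_0\|_1,
\end{equation}
where the Fourier multiplier $m=m_\nu$ is the upper left entry of
\[
 \exp\begin{pmatrix}-\nu|\xi|^2& iB\cdot\xi\\ iB\cdot\xi&-|\xi|^2\end{pmatrix}.
\]
We have $|m_\nu|\le1$, and (\ref{mult}) is preserved by dilations of $m$ and by bounded pointwise
limits. So it holds for $m_0(\mu\,\cdot)$, for every $\mu>0$. Now
\[
 m_0(\mu\xi)=\frac{s_1e^{s_2}-s_2e^{s_1}}{s_1-s_2},
\]
where $s_1,s_2$ are the roots of $s^2+\mu^2|\xi|^2s+\mu^2(B\cdot\xi)^2=0$. For $\xi\ne0$ and
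$\mu\to\infty$, one root tends to $-(B\cdot\xi)^2/|\xi|^2$ and the other to $-\infty$. Hence
(\ref{mult}) holds for $m(\xi)=\exp(-(B\cdot\xi)^2/|\xi|^2)$. Take
$\omega_0=\varphi-\varphi(\cdot-x_0)$ and let $|x_0|\to\infty$. We get $m(D)\varphi\in L^1$, which is
impossible because $m\hat\varphi$ has no limit at the origin. The case $\nu/\eta\to\infty$ is the
same, since the linear system is symmetric under the exchange of $(u,\nu)$ and $(b,\eta)$.
\end{remark}

\end{document}
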